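\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}{Example}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb E}
\newcommand{\rr}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\vep}{\varepsilon}
\newcommand{\se}{\mathsf e}
\newcommand{\oo}{\mathfrak o}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Uniform Poincar\'e inequality for the plasma]
{Uniform Poincar\'e inequality for the one-component plasma\\
in the thermodynamic limit}
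\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Langevin dynamics of the one-component plasma with smeared
charges, in any dimension $d\ge3$ and at any sufficiently high fixed
temperature, has a spectral gap on symmetric observables which does not vanish
in the thermodynamic limit, although the number of particles is conserved. The
gap is asymptotic to the Debye relaxation rate. The radius of the charges may be
any fixed fraction of the interparticle distance, and may go down to the Landau
length up to logarithms. In mean field normalization, the result covers coupling
constants as large as a multiple of $N^{2/d}$. It yields a Poincar\'e inequality
for the infinite plasma, and exponential convergence of the kinetic dynamics at
a rate independent of the volume.
\end{abstract}

\maketitle

\section{Introduction}

The relaxation time of a reversible diffusion with equilibrium $\mu$ is the
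inverse of the best constant in the Poincar\'e inequality
\[
\lambda_1(\mu)\var_\mu(F)\le\int|\nabla F|^2d\mu .
\]
For a system of $N$ particles, the question is how this constant depends on $N$.
When $N$ Brownian particles move in a volume $N$, independently or with short
range forces, long density waves can only decay by diffusion, and $\lambda_1$
tends to zero like $N^{-2/d}$ at best. Charged particles are expected to behave
differently. Consider, on the torus of volume $N$, the system
\begin{equation}\label{SDE}
dX_i(t)=\sqrt2\,dB_i(t)-\beta\sum_{j\ne i}\nabla W(X_i(t)-X_j(t))\,dt,
\qquad i=1,\dots,N,
\end{equation}
where $W$ is the Coulomb interaction in a neutralizing background. Its invariant
measure
\begin{equation}\label{Gibbs}
d\mu^{(N)}=\frac1{Z_N}\exp\Big(-\beta\sum_{i<j}W(x_i-x_j)\Big)dx_1\cdots dx_N
\end{equation}
is the \emph{one-component plasma}, or jellium. The linearized mean field
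equation for a density perturbation is $\partial_tn=\Delta n-\beta n$. It
predicts that every wave, however long, decays at least at the \emph{Debye rate}
$\beta$. Our goal is to prove this prediction for the whole spectrum of the
unlabelled particle system, with $\beta$ fixed and $N\to\infty$.

For regular mean field interactions, Guillin, Liu, Wu and Zhang \cite{GLWZ}
obtained Poincar\'e and logarithmic Sobolev inequalities uniform in $N$ from
estimates on one-particle conditional laws. Their assumptions have since been
considerably relaxed, see \cite{DGPS,Wang,BBD,Mon}. For point charges in the mean
field scaling, which corresponds to $\beta=\Gamma N^{-2/d}$ with $\Gamma$
bounded, uniform inequalities are due to Becker and Menegaki \cite{BM} and to
Guillin, Liu, Nectoux and Wu \cite{GLNW} for small $\Gamma$, and to Rosenzweig
\cite{Ros} in the plane for all $\Gamma$. In that scaling the system is only a
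bounded number of Debye lengths wide. At fixed temperature, the closest results
are those of Chafa\"i \cite{Cha} and Suzuki \cite{Suz}, who computed the
unlabelled gap of the Ginibre gas ($d=2$) and thereby answered, for that gas, a
question going back to \cite{BCF}. Their proofs use holomorphic functions. We
know of no such result in dimension $d\ge3$. The static counterpart of the
problem, Debye screening, is the subject of \cite{BF,Imb}; see also \cite{BL} for
the plane.

Like \cite{Led,GLWZ}, we split the integrated $\Gamma_2$ formula into diagonal and
off-diagonal parts, and like \cite{Wang} we use the positive definiteness of the
interaction. Here, however, the diagonal part gives nothing as $N\to\infty$, and
the gap has to come from the interaction itself. There are two difficulties.

First, the Coulomb Hessian only sees longitudinal displacements. We therefore
lift the dynamics by adding an independent divergence-free electric field. This
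device comes from the Monte Carlo algorithm of Maggs and Rossetto \cite{MR}, for
which a gap was predicted by a linearized analysis in \cite{Mag}. The lifted
dynamics is local, and its Hessian controls transverse displacements as well.

Second, the gain is proportional to the local density, and a large system
contains voids and strong fields somewhere. We prove a Hardy inequality which
shows that no function of moderate energy can concentrate on them.

The paper is organized as follows. Section 2 states the assumptions and the
results. Section 3 constructs the lifted dynamics, and Section 4 contains the
Hardy inequalities. The Poincar\'e inequality is proved in Section 5, and the
kinetic dynamics is treated in Section 6.

\section{Main results}

\subsection{Framework and main assumptions}
Fix $d\ge3$ and a radial probability density $\varphi\in C_c^\infty(B(0,1))$. Put
$\Phi=\varphi*\varphi$. For a kernel $f$ we write $f_r=r^{-d}f(\cdot/r)$. The Green
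function $g$ of a flat cubic torus $\TT$ is the mean zero solution of
$-\Delta g=\delta_0-|\TT|^{-1}$.

\begin{enumerate}
\item[(H1)] \textbf{(Charges of radius $a$)} The torus has volume $N$, and
$W=g*\Phi_a$ with $0<a\le1$.
\item[(H2)] \textbf{(The box contains a Debye length)} $0<\beta\le\frac12$ and
$N\ge\beta^{-d/2}$.
\end{enumerate}
By Newton's theorem, the force between two particles is exactly the Coulomb force
when their distance exceeds $2a$. Our small parameter is the order of magnitude
of $\beta W(0)$,
\[
\tau:=\beta a^{2-d}.
\]
Let $\LL^{(N)}$ be the generator of \eqref{SDE}. A function is \emph{symmetric} if
it is invariant under permutations of the particles, and
$\lambda_1^{\rm sym}(\mu^{(N)})$ is the spectral gap of $\LL^{(N)}$ on symmetric
functions.

\subsection{Uniform Poincar\'e inequality for the plasma}

\begin{thm}\label{thm1}
There are $c_*,C_*>0$, depending only on $d$ and $\varphi$, with the following
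property. Assume (H1), (H2) and
\begin{equation}\label{small}
\vartheta:=C_*\,\tau^{c_*}\log(1/\beta)\le\tfrac12 .
\end{equation}
Then every smooth symmetric $F$ satisfies
\begin{equation}\label{PI}
(1-\vartheta)\,\beta\,\var_{\mu^{(N)}}(F)\le\int|\nabla F|^2d\mu^{(N)} .
\end{equation}
More precisely,
\begin{equation}\label{twosided}
(1-\vartheta)\beta\le\lambda_1^{\rm sym}(\mu^{(N)})\le\beta+C_*a^{-d}N^{-2/d}.
\end{equation}
Moreover, for the same functions $F$,
\begin{equation}\label{CZ}
\int\|\nabla^2F\|_{\rm HS}^2\,d\mu^{(N)}\le C_*\log(1/\beta)\int(\LL^{(N)}F)^2d\mu^{(N)} .
\end{equation}
\end{thm}

The proof is in Section 5. For each fixed $a$, condition \eqref{small} holds for
all $\beta\le\beta_0(a)$, whatever $N$ is, and $\vartheta\to0$ as $\beta\to0$. So
\eqref{twosided} identifies the gap of the large system with the Debye rate to
leading order. Condition \eqref{small} also allows
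$a=\beta^{1/(d-2)}\log^K(1/\beta)$ for a large $K$ and small $\beta$. Here
$\beta^{1/(d-2)}$ is the Landau length, the typical distance of closest approach
of two point charges.

The inequality passes to infinite volume. Call \emph{cylindrical} a function of a
locally finite configuration $\mathcal C\subset\rr^d$ of the form
$F=\Theta(\sum_{x\in\mathcal C}f_1(x),\dots,\sum_{x\in\mathcal C}f_m(x))$, with
$\Theta\in C_b^\infty(\rr^m)$ and $f_l\in C_c^\infty(\rr^d)$.

\begin{cor}\label{cor}
Fix $a,\beta$ satisfying \eqref{small}. Let $\mathbb P$ be any limit point, as
$N\to\infty$, of the periodic point processes defined by $\mu^{(N)}$. For every
cylindrical $F$,
\[
(1-\vartheta)\,\beta\,\var_{\mathbb P}(F)\le\ee_{\mathbb P}\sum_{x\in\mathcal C}|\nabla_xF|^2 .
\]
\end{cor}

\begin{proof}
The periodic processes have intensity one, so limit points exist. Both $F$ and
$\sum_x|\nabla_xF|^2$ are vaguely continuous. The first is bounded. The second is
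dominated by a smooth compactly supported linear statistic, whose second moment
is bounded in $N$ by \eqref{PI}. We may therefore pass to the limit in \eqref{PI}.
\end{proof}

\begin{exa}[Mean field scaling]
Rescaled to the unit torus, \eqref{Gibbs} is the mean field measure with
Hamiltonian $\frac\Gamma N\sum_{i<j}g*\Phi_{aN^{-1/d}}(x_i-x_j)$, where
$\Gamma=\beta N^{2/d}$. By Theorem \ref{thm1}, its symmetric gap is at least
$(1-\vartheta)\Gamma$ throughout the range $1\le\Gamma\le\beta_0(a)N^{2/d}$. The
repulsion thus accelerates the relaxation in proportion to its strength.
\end{exa}

\begin{rmk}
Symmetry cannot be dropped. A Fourier mode of the single variable $x_1$ has
Rayleigh quotient $4\pi^2N^{-2/d}$. In particular \eqref{PI} cannot follow from a
criterion that applies to all functions, such as those of \cite{GLWZ,BM,GLNW}. The
statement is also false for $d=1$, where $\exp(2\pi i\sum_jx_j/N)$ has Rayleigh
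quotient $4\pi^2/N$.
\end{rmk}

\begin{rmk}
We do not treat point charges ($a=0$): the proof needs $\tau$ to be small, in
particular in Step 2 of Proposition \ref{Bochner}. In this respect Theorem
\ref{thm1} does not contain the mean field results of \cite{BM,GLNW}. We do not
prove a logarithmic Sobolev inequality either. Some restriction on $\beta$ should
be necessary, since the plasma is expected to crystallize at low temperature.
\end{rmk}

\subsection{Exponential convergence of the kinetic dynamics}
Give the particles velocities and a friction $\gamma>0$:
\[
dX_i=v_i\,dt,\qquad
dv_i=-\beta\sum_{j\ne i}\nabla W(X_i-X_j)\,dt-\gamma v_i\,dt+\sqrt{2\gamma}\,dB_i .
\]
Let $(Q_t)$ be the semigroup and $\pi^{(N)}=\mu^{(N)}\otimes\mathcal N(0,I_{dN})$ the
equilibrium.

\begin{thm}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, there are $K,\nu>0$, depending only on
$d,\varphi,\beta,\gamma$, such that
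\[
\var_{\pi^{(N)}}(Q_tF)\le Ke^{-\nu t}\var_{\pi^{(N)}}(F),\qquad t\ge0,
\]
for every symmetric $F\in L^2(\pi^{(N)})$.
\end{thm}

\section{A local lift of the dynamics}

\subsection{Debye units and notation}
From now on all lengths are multiplied by $\sqrt\beta$. The torus $\TT$ has side
$L=\sqrt\beta N^{1/d}\ge1$, $g$ is its Green function, and $\mu^{(N)}$ becomes
$\mu\propto e^{-H}dx$, with generator $\LL$, where
\[
H=\vep\sum_{i<j}g*\Phi_\eta(x_{ij}),\qquad x_{ij}=x_i-x_j,\qquad
\vep=\beta^{d/2}=\frac{L^d}N,\qquad\eta=a\sqrt\beta .
\]
Thus $\tau=\vep\eta^{2-d}$ and $\eta^d\le\vep\le\tau^{d/2}$, and the gap to be proved is
$1-\vartheta$. The empirical density $\rho=\vep\sum_i\delta_{x_i}$ has average one.

Kernels on $\rr^d$ are identified with their periodizations, $|y|$ is the distance
to $0$ in $\TT$, and $\|\cdot\|$ is the norm of $L^2(\TT)$. Constants $c,C$ depend only
on $d,\varphi$. Taking $C_*$ large, we may assume that $\tau$ is as small as we like.
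We use three more lengths $s\ll\sigma\ll\ell\ll1$:
\[
s^d\asymp\vep\tau^{-1/4}\ \text{ with }L/s\in\mathbb N,\qquad\sigma=\sqrt s,\qquad
\ell=\tau^{c_*}.
\]
Note that $\sigma\le C\tau^{1/6}$. The symbol $\oo$ denotes any positive quantity
bounded by $C\tau^c\ell^{-C}$, with $c,C$ independent of $c_*$. Finitely many such
bounds occur, and we fix $c_*$ so small that each of them is at most $C\ell$.

Let $P(k)=k\otimes k/|k|^2$, $P(0)=0$, and $P^\perp=I-P$. A kernel \emph{has size $r$}
if it equals $f_r$, where $f$ is radial, has integral one, and lies in a fixed
bounded subset of the Schwartz class. Suppose that $f,f'$ have sizes
$r\le r'\le1$, and let $v$ have symbol $(\hat f-\hat f')/|k|^2$. On $\rr^d$, the radial
derivative of $v$ at $y$ is a constant times $|y|^{1-d}\int_{B(0,|y|)}(f-f')$. Hence,
for every $M$,
\begin{equation}\label{Newton}
|\nabla^jv(y)|\le C_M(|y|+r)^{2-d-j}(1+|y|/r')^{-M},\qquad j=0,1,2 .
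\end{equation}
The symbol $\hat fP+\hat f'P^\perp$ has kernel $f'I-\nabla^2v$, which is therefore
rapidly decreasing. This cancellation makes the lifted dynamics local.

Fix a radial Schwartz probability density $\chi^0$ whose Fourier transform is
supported in the unit ball, and set
\[
\chi=\varphi_\eta*\chi^0_\ell,\qquad\Psi=\chi*\chi,\qquad
\hat u=(\hat\Phi_\eta-\hat\Psi)/|k|^2 .
\]
Then $\Psi\ge0$, $\hat u\ge0$, and $u$ satisfies \eqref{Newton} with $r=\eta$, $r'=\ell$.

\subsection{The lift}
Let $\mathcal V$ be the finite-dimensional Euclidean space of real divergence-free
vector fields on $\TT$ with frequencies $|k|\le1/\ell$, constant fields included.
Let $\xi$ be a standard Gaussian vector of $\mathcal V$, independent of $x\sim\mu$, and
let $\ee$ be the joint expectation. All functions of $(x,\xi)$ below are locally
Lipschitz and have, with the derivatives we use, polynomial growth. If
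$\partial_\xi G\in\mathcal V$ is the gradient in $\xi$, define
\[
Z_iG=\nabla_iG-\sqrt\vep\,(\chi*\partial_\xi G)(x_i),\qquad VG=\curl\partial_\xi G .
\]
Here $(\curl v)_{pq}=\partial_pv_q-\partial_qv_p$ and
$|\curl v|^2=\sum_{p<q}(\curl v)_{pq}^2$, so that $\|VG\|=\|\nabla\partial_\xi G\|$. Put
\[
|\mathbf ZG|^2=\sum_i|Z_iG|^2+\|VG\|^2,\qquad\EE(G)=\ee|\mathbf ZG|^2 .
\]
If $G$ depends on $x$ only, then $\EE(G)=\int|\nabla G|^2d\mu$. All these vector fields
commute, except that
\begin{equation}\label{comm}
[Z_{ip},Z_{iq}]G=-\sqrt\vep\,(\chi*VG)_{pq}(x_i).
\end{equation}
The adjoint of $Z_i$ is $Z_i^*=-Z_i-E_i$, where $E_i=E(x_i)$ and $E$ is the total field
\[
E=-\nabla g*\Phi_\eta*\rho+\sqrt\vep\,\chi*\xi=\bar E-\nabla u*\rho,\qquad
\bar E=-\nabla g*\Psi*\rho+\sqrt\vep\,\chi*\xi .
\]
For fixed $y$ we have $Z_iE(y)=-\vep K(y-x_i)$, where $K$ has symbol
$\hat\Phi_\eta P+\hat\Psi P^\perp$. In other words $K=\Psi I-\nabla^2u$. Consequently, for
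$j\ne i$,
\begin{equation}\label{ZE}
Z_iE_j=-\vep K(x_{ij}),\qquad
Z_iE_i=\nabla\bar E(x_i)-\vep\Psi(0)I-\vep\sum_{l\ne i}\nabla^2u(x_{il}).
\end{equation}
Since $\dv\bar E=\Psi*\rho-1$ and $-\Delta u=\Phi_\eta-\Psi$, taking the trace gives
\begin{equation}\label{trace}
Z_i\cdot E_i=w_i-\kappa,\qquad w_i=\vep\sum_{j\ne i}\Phi_\eta(x_{ij})\ge0,\qquad
\kappa=1+(d-1)\vep\Psi(0)=1+\oo .
\end{equation}
The operator associated with $\EE$ is $A=A_0+\sum_{i=1}^NA_i$, where $A_i=Z_i^*\cdot Z_i$
and $A_0=V^*V$. In an orthonormal basis of $\mathcal V$ made of real Fourier modes,
$A_0$ is the Ornstein--Uhlenbeck operator
$\sum_\alpha|k_\alpha|^2\partial_\alpha^*\partial_\alpha$.

\begin{lem}\label{reduction}
Suppose that $\ee(AF)^2\ge\lambda\,\EE(F)$ for all symmetric
$F\in C_c^\infty(\TT^N\times\mathcal V)$. Then
$\lambda_1^{\rm sym}(\mu)\ge\lambda(1-e^{-1/\vep})$.
\end{lem}

\begin{proof}
Chernoff's theorem \cite{Che} states that a symmetric first order differential
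operator with bounded principal symbol on a complete manifold is essentially
self-adjoint on $C_c^\infty$, together with all its powers. Apply it to
$(F,X)\mapsto(\mathbf Z^*X,\mathbf ZF)$, whose square is $A\oplus\mathbf Z\mathbf Z^*$. It
shows that $C_c^\infty$ is a core for $A$. Hence $A$ has no spectrum in $(0,\lambda)$ on
symmetric functions.

An element of $\ker A$ is annihilated by $V$ and by all the $Z_i$. It therefore
depends on $\xi$ only through the constant mode $L^{-d/2}\xi_0$, and it is annihilated
by $\nabla_i-N^{-1/2}\partial_{\xi_0}$. So it is a function of
$\Sigma+\sqrt N\xi_0\in\TT$, where $\Sigma=\sum_ix_i$. By translation invariance,
$\Sigma$ and $\Sigma+\sqrt N\xi_0$ are uniform on $\TT$. If $F=F(x)$ has mean zero, its
projection on $\ker A$ thus has squared norm at most
\[
\sum_{k\ne0}e^{-N|k|^2}\big|\ee[Fe^{ik\cdot\Sigma}]\big|^2\le e^{-4\pi^2N/L^2}\,\ee F^2 .
\]
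We conclude because $N/L^2=L^{d-2}/\vep\ge1/\vep$.
\end{proof}

\section{Hardy inequalities for the density and the field}

No symmetry of $G$ is assumed in this section. Let $\omega\ge0$ be smooth on $\TT$, and
write $\omega_i=\omega(x_i)$, and similarly for its derivatives. Integration by parts in
$Z_i$ and \eqref{trace} give the ground state identity
\begin{equation}\label{GS}
\ee\big[\omega_i|Z_iG+\tfrac12E_iG|^2\big]
+\tfrac12\ee\big[G^2\big(\omega_i(\tfrac12|E_i|^2+w_i-\kappa)+\nabla\omega_i\cdot E_i\big)\big]
=\ee\big[\omega_i|Z_iG|^2\big],
\end{equation}
whose unweighted one-particle form is used in \cite{BM,GLNW}. They also give
\begin{equation}\label{IBP}
\ee[G^2\nabla\omega_i\cdot E_i]=-\ee[G^2\Delta\omega_i]-2\ee[G\,\nabla\omega_i\cdot Z_iG].
\end{equation}

\subsection{Small scales}

\begin{lem}\label{tagged}
Let $\nu_i(r)=\vep r^{-d}\#\{j\ne i:|x_{ij}|\le r\}$. For $\eta\le r\le\frac14$,
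\[
\ee[\nu_i(r)G^2]\le C\,\ee[\nu_i(\tfrac14)G^2]+C\tau\,\EE(G).
\]
\end{lem}

\begin{proof}
Let $M=\sup_{\eta\le r\le1/4}\ee[\nu_i(r)G^2]$ and $0<\theta\le\frac18$. For $\eta\le r\le\theta$
take $\omega(y)=\zeta(y)(|y|^2+r^2)^{1-d/2}$, where $\zeta$ is a cutoff equal to $1$ on
$B(0,\frac18)$ and supported in $B(0,\frac14)$. Then
\[
-\Delta\omega\ge cr^{-d}1_{B(0,r)}-C1_{B(0,1/4)},\qquad|\nabla\omega|\le C(|y|+r)^{1-d}.
\]
Use \eqref{GS} and \eqref{IBP} for a particle $j\ne i$ and the weight
$\omega(\cdot-x_i)$, and drop the nonnegative terms. With $\omega$ evaluated at $x_{ji}$,
Young's inequality gives
\[
\ee[-\Delta\omega\,G^2]\le\ee\big[(2\omega+\theta r^{d-2}|\nabla\omega|^2)G^2\big]
+C\theta^{-1}r^{2-d}\,\ee|Z_jG|^2 .
\]
Multiply by $\vep$, sum over $j$ and decompose into dyadic annuli. This yields
\[
\ee[\nu_i(r)G^2]\le C\theta M+C_\theta\,\ee[\nu_i(\tfrac14)G^2]+C_\theta\tau\,\EE(G).
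\]
The same bound is trivial for $r\ge\theta$. Take the supremum over $r$, with $\theta$ small.
\end{proof}

The next lemma follows the cell method for the dilute Bose gas \cite{LY,LPS}.

\begin{lem}\label{cell}
Let $Q$ be a cube of side $r\ge\eta$. Let $h(n,r)$ be the infimum of
$\int_{Q^n}\big(|\nabla f|^2+\vep\sum_{i\ne j}\Phi_\eta(x_{ij})f^2\big)$ over $f\in H^1(Q^n)$ with
$\int f^2=1$. Then
\[
h(n,r)\ge c\,\vep r^{-d}n(n-1).
\]
If $n\le\tau^{-1/2}$, then $c$ may be replaced by $1-C\tau^{1/2}-C\eta/r$.
\end{lem}

\begin{proof}
Fix $c_1\le1$ such that $\Phi_\eta(x-y)\ge c\eta^{-d}$ whenever $x,y$ lie in a cube of side
$c_1\eta$. We first take $n=2$ and allow any $r\ge c_1\eta/2$. Let $f_1(y)$ be the average
of $f(x,y)$ over $x$, and $f_2$ the average over both variables. We have
$\vep\|\Phi_\eta\|_{L^{d/2}}\le C\tau$ and $\vep r^{2-d}\le C\tau$. The Sobolev--Poincar\'e
inequality for $f-f_1$ and the Poincar\'e inequality for $f_1-f_2$ thus give
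$\iint\vep\Phi_\eta(x-y)(f-f_2)^2\le C\tau\iint|\nabla f|^2$. Also
$r^{2d}f_2^2\ge\iint f^2-Cr^2\iint|\nabla f|^2$. So for $0<\theta<1$,
\begin{equation}\label{twobody}
\iint\vep\Phi_\eta(x-y)f^2\ge(1-\theta)\,b\,\vep r^{-d}\iint f^2-C\theta^{-1}\tau\iint|\nabla f|^2,
\end{equation}
where $b=r^{-d}\iint_{Q^2}\Phi_\eta(x-y)\ge\max(c,1-C\eta/r)$. Summing over all pairs, with
$\theta$ a large multiple of $\tau^{1/2}$, proves the second assertion.

With $\theta=\frac12$, \eqref{twobody} gives $h(2,r)\ge c\vep r^{-d}$. Grouping the particles in
disjoint pairs, we get $h(n,r)\ge c\vep r^{-d}(n-1)_+$. Now let $r\ge\eta$ and $n\ge2$, and
cut $Q$ into $m^d$ equal cubes, where
$m=\min(\lfloor(n/2)^{1/d}\rfloor,\lceil r/(c_1\eta)\rceil)$. Fix the subcube of each particle,
and let $n_1,n_2,\dots$ be the occupation numbers. If $m$ is the first of the two
numbers, use the linear bound in each subcube and $\sum_l(n_l-1)_+\ge n/2$. Otherwise
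the potential alone is at least
$c\vep\eta^{-d}\sum_ln_l(n_l-1)\ge c\vep\eta^{-d}n^2/(2m^d)$. Both cases give $c\vep r^{-d}n^2$.
\end{proof}

\subsection{A Caccioppoli inequality}
Let $\rho_\sigma=\varphi_\sigma*\rho$. Let $\chi'$ be the kernel of size $\ell$ with symbol
$\hat\chi/\hat\varphi_\sigma$; it is well defined because $\sigma\ll\ell$. Introduce the coarse
field $\se$ and the positive measure $D$ on $\TT$:
\[
\se=-\nabla g*\rho_\sigma+\sqrt\vep\,\chi'*\xi,\qquad
D=\big(|\nabla\se|^2+|\se|^2\wedge1\big)dy+|E|^2\rho .
\]
Gauss' law reads $\dv\se=\rho_\sigma-1$.

A \emph{scale} is a number $R=2^{-j}L\ge1$ with $j\ge0$ an integer. Let $\omega_L=1$, and for
$R<L$ let $\omega_R$ be the periodization of $(1+|y|^2/R^2)^{-d}$. Then
\[
\omega_R\asymp(1+|y|/R)^{-2d},\qquad|\nabla^j\omega_R|\le C(R+|y|)^{-j}\omega_R\quad(j=1,2).
\]
For a function or a measure $f$ on $\TT$ set
\[
[f]_R=R^{-d}\int\omega_Rf,\qquad m_R=\big[(R+|y|)^{-2}|\se|^2\big]_R^{1/2}.
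\]

\begin{lem}\label{Cacc}
There is a constant $C_0$ such that, for every scale $R$ and every $G$,
\[
\ee\big[[D]_RG^2\big]\le C_01_{R<L}\,\ee[m_R^2G^2]+\oo\,\ee G^2+C\vep R^{-d}\EE(G).
\]
\end{lem}

\begin{proof}
We drop the index $R$. For random variables $U,U'$ write $U\preceq U'$ if
\[
\ee[UG^2]\le\ee[U'G^2]+\oo\,\ee G^2+C\vep R^{-d}\EE(G)\qquad\text{for all }G.
\]
Note that $U\preceq C$ implies $\oo\,U\preceq0$. Every term containing $m$ below comes from a
derivative of $\omega$, and is absent when $R=L$.

\smallskip
\emph{Step 1: second moments of the density.} Let $f^2$, with $f\ge0$, be the Lebesgue
density of the $x$-marginal of the measure $\ee[\,\cdot\,G^2]$. The $\xi$-part of $Z_i$ is a
translation, so the Cauchy--Schwarz inequality gives
$\int\omega_i|\nabla_if|^2dx\le\ee[\omega_i|Z_iG+\frac12E_iG|^2]$.

Partition $\TT$ into cubes $Q$ of side $r\in[\eta,1]$. Let $n_Q$ be the number of
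particles in $Q$ and $\omega_Q=\min_Q\omega$. Sum \eqref{GS} over $i$, fix the cube of each
particle, and use the definition of $h$ in each cube. We obtain
\begin{equation}\label{master}
\vep R^{-d}\sum_Q\omega_Qh(n_Q,r)+\tfrac12[|E|^2\rho]-\kappa[\rho]
+[\nabla\log\omega\cdot E\,\rho]\preceq0 .
\end{equation}
The last three terms add up to at least $-C[\rho]$. By Lemma \ref{cell},
\[
\vep^2R^{-d}r^{-d}\sum_Q\omega_Qn_Q(n_Q-1)\preceq C[\rho].
\]
For $r\asymp1$, the inequality $\vep n\le\theta\vep^2n(n-1)+C_\theta$ then gives $[\rho]\preceq C$.
Averaging over translations of the partition, we get
\begin{equation}\label{crude}
\vep^2R^{-d}r^{-d}\sum_{i\ne j}\omega_i1_{|x_{ij}|\le r}\preceq C\quad(\eta\le r\le\tfrac14),
\qquad[\rho]+[\bar\rho^2]\preceq C .
\end{equation}
Here $\bar\rho$ is the function equal to $\vep s^{-d}n_Q$ on each cube $Q$ of a partition of
side $s$.

\smallskip
\emph{Step 2: the divergence of $\se$.} Take $r=s$, so that $n_Q\asymp\tau^{-1/4}\bar\rho$ and
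$\eta/s\le\oo$. Lemma \ref{cell} gives
\[
\vep s^{-d}h(n_Q,s)\ge2\bar\rho-1+c(\bar\rho-1)^2-\oo(1+\bar\rho^2).
\]
Indeed, its second assertion applies if $n_Q\le\tau^{-1/2}$; otherwise $\bar\rho$ is large and
the first assertion suffices. The numbers $[\bar\rho]$, $\kappa[\rho]$ and $[\rho_\sigma]$ differ by
at most $\oo[\rho]$. So \eqref{master} and \eqref{crude} imply
\begin{equation}\label{fine}
c[(\bar\rho-1)^2]+\tfrac12[|E|^2\rho]+[\rho_\sigma-1]+[\nabla\log\omega\cdot E\,\rho]\preceq0 .
\end{equation}
Since $|\rho_\sigma-\varphi_\sigma*\bar\rho|\le C\frac s\sigma\fint_{B(\cdot,2\sigma)}\bar\rho$, we have
$[(\rho_\sigma-1)^2]\preceq C[(\bar\rho-1)^2]$ and $[\rho_\sigma^2]\preceq C$.

Next, $E-\varphi_\sigma*\se=-\nabla g*(\Phi_\eta-\Phi_\sigma)*\rho$. By Newton's theorem, this kernel
vanishes at $0$ and is bounded by $C(|y|+\eta)^{1-d}1_{|y|\le2\sigma}$. A dyadic
decomposition and \eqref{crude} give
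\begin{equation}\label{Ee}
[\,|E-\varphi_\sigma*\se|\,\rho\,]\preceq0 .
\end{equation}
So we may replace $E$ by $\varphi_\sigma*\se$ in the last term of \eqref{fine}. Moving the
convolution onto $\rho$ turns this term into $[\nabla\log\omega\cdot\se\,\rho_\sigma]$, with an error
at most $C\sigma m[\rho_\sigma^2]^{1/2}$. By Gauss' law,
$[\rho_\sigma-1]=-[\nabla\log\omega\cdot\se]$. The last two terms of \eqref{fine} therefore
combine into $[\nabla\log\omega\cdot\se\,(\rho_\sigma-1)]$, which is bounded in absolute value by
$Cm[(\rho_\sigma-1)^2]^{1/2}$. We conclude that
\begin{equation}\label{div}
[(\dv\se)^2]+[|E|^2\rho]\preceq Cm^2 .
\end{equation}

\smallskip
\emph{Step 3: the remaining terms.} For $v\in\mathcal V$, Gaussian integration by parts
gives
\[
\ee[\langle v,\xi\rangle^2G^2]\le2\|v\|^2\,\ee G^2+4\,\ee\langle v,\partial_\xi G\rangle^2 .
\]
Apply this to the linear forms $(\chi'*\curl\xi)_{pq}(y)$, for which
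$\|v\|^2\le C\ell^{-d-2}$, and integrate against $\vep R^{-d}\omega(y)dy$. As $|\hat\chi'|\le2$, we
get $[|\curl\se|^2]\preceq0$. The identity $\|\nabla v\|^2=\|\dv v\|^2+\|\curl v\|^2$ for
$v=\sqrt\omega\,\se$, together with \eqref{div}, yields $[|\nabla\se|^2]\preceq Cm^2$.

Finally, $|\se|^2\wedge1\le2\rho_\sigma(|\se|^2\wedge1)+4(\rho_\sigma-1)^2$. The function
$|\cdot|^2\wedge1$ is $2$-Lipschitz, so the Poincar\'e inequality on balls of radius $\sigma$
gives
\[
[\rho_\sigma(|\se|^2\wedge1)]\le C[|E|^2\rho]+C[\,|E-\varphi_\sigma*\se|\,\rho\,]
+C\sigma\big[|\nabla\se|^2+\bar\rho^2\big]\preceq Cm^2 .\qedhere
\]
\end{proof}

\subsection{Exclusion of voids and of strong fields}
The term $m_R^2$ in Lemma \ref{Cacc} cannot be removed by a local argument, because
nothing moves inside a large void. We go instead to the largest scale at which
the field is large. The argument is in the spirit of De Giorgi's iteration and of
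the bootstrap on scales in \cite{AS}. Set
\[
\NN(z)=\int_\TT(1+|y-z|)^{-d-1}D\big(B(y,2)\big)^{1/2}dy .
\]

\begin{prop}\label{Hardy}
For every $z\in\TT$ and every $G$,
\[
\ee[\NN(z)G^2]\le\oo\,\big(\ee G^2+\EE(G)\big).
\]
\end{prop}

\begin{proof}
By translation invariance it suffices to treat $\Xi=D(B(0,2))^{1/2}$ in place of
$\NN(z)$. Note that $\Xi^2\le CR^d[D]_R$ at every scale. Put $M_R=\max_{R'\ge R}m_{R'}$. We
have $m_R\le C_1m_{2R}$ for some $C_1\ge1$.

\smallskip
\emph{Step 1: two deterministic bounds.} Suppose that $M_R\le\delta'$, where $\delta'$ is
small and $\delta'R^2\ge1$. Let $r\ge R$ be a scale, and let $Q_r$ be the cube of side $r$
centred at $0$. Then $\fint_{Q_r}|\se|^2\le C\delta'^2r^2$. With $t=\sqrt{\delta'}\,r\ge1$, we have
\[
|\se|^2\le t^2(|\se|^2\wedge1)+t^{-4/d}|\se|^{2+4/d}.
\]
The Gagliardo--Nirenberg inequality reads
\[
\fint_{Q_r}|\se|^{2+4/d}\le C\Big(\fint_{Q_r}|\se|^2\Big)^{2/d}
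\fint_{Q_r}\big(r^2|\nabla\se|^2+|\se|^2\big).
\]
After absorbing the last term, we get $r^{-2}\int_{Q_r}|\se|^2\le C\delta'^{2/d}D(Q_r)$.
Multiplying by $R^{-d}(R/r)^{2d}$ and summing over $r$ gives $m_R^2\le C\delta'^{2/d}[D]_R$. We
can therefore fix a small constant $\delta$, and then a large constant $R_0$, such that
\begin{equation}\label{DG}
R\ge R_0,\quad M_R\le2C_1\delta\quad\Longrightarrow\quad C_0m_R^2\le\tfrac12[D]_R .
\end{equation}
At the top scale, if $[D]_L\le\frac12$ then $|\se|\le1$ on half of $\TT$. The Poincar\'e
inequality on $\TT$ then gives $m_L\le C/L+C[D]_L^{1/2}$. Increasing $R_0$, we get
\begin{equation}\label{top}
L\ge R_0,\quad m_L\ge\delta/2\quad\Longrightarrow\quad[D]_L\ge c .
\end{equation}

\smallskip
\emph{Step 2: the gradient of $m_R$.} We have $Z_i\se=-\vep K'(\cdot-x_i)$, where $K'$ has
symbol $\hat\varphi_\sigma P+\hat\chi'P^\perp$. By \eqref{Newton},
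$|K'(y)|\le C\sigma^{-d}(1+|y|)^{-2d}$. Since $m_R$ is a weighted $L^2$ norm of $\se$,
\[
|\mathbf Zm_R|^2\le C\vep\sigma^{-2d}[\rho]_R+C\vep\ell^{-2}\le C(1+[\rho]_R).
\]
Gauss' law gives $[\rho]_R\le C(1+m_R)$, and $[\rho]_L=1$. So $|\mathbf Zm_L|\le C$ everywhere,
while $|\mathbf Zm_R|+|\mathbf ZM_R|\le C$ almost everywhere on $\{M_R\le2C_1\delta\}$.

\smallskip
\emph{Step 3: conclusion.} Write $\mathcal Q=\ee G^2+\EE(G)$. If $L\le2R_0$, Lemma \ref{Cacc} with
$R=L$ gives $\ee[\Xi^2G^2]\le\oo\,\mathcal Q$, and the Cauchy--Schwarz inequality concludes.

Otherwise let $R_1$ be the scale in $[R_0,2R_0)$. The probability space is covered by
the events
\[
S=\{M_{R_1}\le\delta\},\qquad S_R=\{m_R>\delta\ge M_{2R}\}\quad(R_1\le R<L),\qquad
S_L=\{m_L>\delta\}.
\]
For $R<L$, let $\zeta\in[0,1]$ be a Lipschitz function of $(m_R,M_R)$ equal to $1$ on $S_R$ and
supported in $\{m_R\ge\delta/2,\ M_R\le2C_1\delta\}$. For $R=L$, let $\zeta$ be a function of $m_L$
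equal to $1$ on $S_L$ and supported in $\{m_L\ge\delta/2\}$. By Step 2, $|\mathbf Z\zeta|\le C$. By
\eqref{DG} and \eqref{top}, $[D]_R\ge c$ on the support of $\zeta$.

Apply Lemma \ref{Cacc} to $\zeta G$. By \eqref{DG} and this lower bound, the first two
terms on its right-hand side are absorbed. Hence
$\ee[1_{S_R}[D]_RG^2]\le C\vep R^{-d}\mathcal Q$. On $S_R$ we have $\Xi\le CR^{d/2}[D]_R$, so
\[
\sum_R\ee[1_{S_R}\Xi\,G^2]\le C\vep\sum_RR^{-d/2}\,\mathcal Q\le C\vep\,\mathcal Q .
\]
For $S$, use a cutoff supported in $\{M_{R_1}\le2\delta\}$. Lemma \ref{Cacc} and \eqref{DG} give
$\ee[1_S\Xi^2G^2]\le\oo\,\mathcal Q$, and we conclude as before.
\end{proof}

We record what $\NN$ controls. First,
$\NN(z)\le(1+|z-z'|)^{d+1}\NN(z')$, and
\[
D(B(z,1))^{1/2}+\int(1+|y-z|)^{-d-1}|\nabla\se(y)|\,dy\le C\NN(z).
\]
Next, $\bar E$ is obtained from $\se$ by a multiplier $\hat fP+\hat f'P^\perp$ with $f,f'$ of size
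$\ell$: take $f=\chi*\chi'$, and $\hat f'=\hat\varphi_\sigma$ on $\{|k|\le1/\ell\}$. By \eqref{Newton} and
Gauss' law, for $\ell\le r\le\frac12$,
\begin{equation}\label{control}
\begin{gathered}
|\nabla\bar E(z)|+|\Psi*\rho(z)-1|\le C\ell^{-d}\NN(z),\qquad
\rho(B(z,r))\le C_2\big(r^d+\NN(z)\big),\\
\int(1+|y-z|)^{-d-1}\rho(dy)\le C\big(1+\NN(z)\big).
\end{gathered}
\end{equation}

\section{Uniform Poincar\'e inequality: proof of Theorem \ref{thm1}}

The symmetry of $F$ is used only through the following lemma, which will show that
neighbouring particles carry almost the same gradient.

\begin{lem}\label{odd}
On $B(0,\frac14)\subset\rr^d$, let $\psi$ be smooth and even with $\Delta\psi\le1$, and let $U$ be
smooth and odd. Then
\[
\int_{B(0,1/8)}(|y|+\ell)^{-d-1}U^2e^{-\psi}dy
\le C\int_{B(0,1/4)}(|y|+\ell)^{1-d}\big(|\nabla U|^2+U^2\big)e^{-\psi}dy .
\]
\end{lem}

\begin{proof}
After multiplication by a radial cutoff, we may assume that $U$ has compact support.
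Put $t=(|y|^2+\ell^2)^{1/2}$, $\omega=t^{1-d}$, $f=Ue^{-\psi/2}$ and
$T=e^{-\psi/2}\nabla U=\nabla f+\frac12f\nabla\psi$. Expand $\int\omega|T|^2$, integrate the cross term by
parts, and use $f^2\nabla\psi=2fT-\nabla f^2$. This gives
\[
\int\omega|\nabla f|^2-\tfrac12\int f^2\Delta\omega
\le\int\omega\big(|T|^2+\tfrac12f^2\big)+\int|\nabla\omega||f||T| .
\]
One computes $\Delta\omega\le(d-1)t^{-d-1}$. Since $f$ is odd, the Poincar\'e inequality on
spheres gives $\int\omega|\nabla f|^2\ge(d-1)\int t^{-d-1}f^2$. So the left-hand side is at least
$\frac{d-1}2\int t^{-d-1}f^2$. Conclude with $|\nabla\omega|\le Ct^{-d}$ and Young's inequality.
\end{proof}

For a smooth symmetric $F(x,\xi)$, write $X_i=Z_iF$ and
\[
\cS=\EE(F)+\sum_i\EE(X_i)+\int_\TT\EE\big(VF(z)\big)dz ,
\]
where $\EE$ acts componentwise. Put $\Lambda=\log(1/\beta)$. By \eqref{small},
$\ell\Lambda\le1/(2C_*)$ is as small as we like.

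\begin{prop}\label{Bochner}
For such $F$,
\[
\ee(AF)^2\ge(1-C\ell\Lambda)\,\EE(F)\qquad\text{and}\qquad\cS\le C\Lambda\,\ee(AF)^2 .
\]
\end{prop}

\begin{proof}
We have $\cS=\EE(F)+\DD+\DD'$, where
\[
\DD=\sum_{i\ne j}\ee|Z_jX_i|^2+2\sum_i\ee\|VX_i\|^2+\int\ee\|V(VF(z))\|^2dz,\qquad
\DD'=\sum_i\ee|Z_iX_i|^2 .
\]
Set $\cS_0=\EE(F)+\DD+\sum_{i\ge1}\ee(A_iF)^2$ and $Y=\chi*VF$. Since $\partial_\xi F$ is
divergence-free, $-\Delta(\chi*\partial_\xi F)_p=\sum_q\partial_qY_{pq}$. Expand $(AF)^2$ and keep
the squares $(A_iF)^2$, $i\ge1$, as they are. In all the other terms, integrate by parts
twice and use \eqref{ZE}. This gives
\begin{equation}\label{G2}
\ee(AF)^2=\sum_{i\ge1}\ee(A_iF)^2+\DD+\ee\|\nabla VF\|^2+\mathrm I+\mathrm{II}+\mathrm{III},
\end{equation}
where
\begin{gather*}
\mathrm I=\vep\sum_{i\ne j}\ee[\Psi(x_{ij})X_i\cdot X_j],\qquad
\mathrm{II}=-\vep\sum_{i\ne j}\ee[X_i\cdot\nabla^2u(x_{ij})X_j],\\
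\mathrm{III}=-2\sqrt\vep\sum_{i,p,q}\ee[X_{ip}\,\partial_qY_{pq}(x_i)].
\end{gather*}
Apply Proposition \ref{Hardy} to $VF(z)$, and to $\zeta(x_i-z)X_i$ with a fixed bump function
$\zeta$, and integrate over $z$. We get
\begin{equation}\label{H1}
\sum_i\ee[\NN(x_i)|X_i|^2]+\ee\int\NN\,|VF|^2dz\le\oo\,\cS .
\end{equation}
Together with Lemma \ref{tagged} and \eqref{control}, this gives
\begin{equation}\label{H2}
\sum_i\ee[\nu_i(r)|X_i|^2]\le C\EE(F)+\oo\,\cS,\qquad\eta\le r\le\tfrac14 .
\end{equation}

\smallskip
\emph{Step 1: the long range term produces the gap.} We have
\[
\mathrm I=\sum_i\ee\big[(\Psi*\rho(x_i)-\vep\Psi(0))|X_i|^2\big]
-\frac\vep2\sum_{i\ne j}\ee[\Psi(x_{ij})|X_i-X_j|^2].
\]
By \eqref{control} and \eqref{H1}, the first sum is at least $\sum_i\ee|X_i|^2-\oo\,\cS$. In the
second sum we use $\Psi(y)\le C\ell(|y|+\ell)^{-d-1}$. The pairs with $|x_{ij}|\ge\frac18$
contribute at most $C\ell\cS$, by the same two inequalities.

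For a pair with $|x_{ij}|<\frac14$, write $x_i=z_0+y/2$ and $x_j=z_0-y/2$. Call the pair
\emph{good} if the other $N-2$ particles give $\rho$-mass at most $2C_2r^d$ to every ball
$B(z,r)$ with $|z-z_0|\le\frac14$ and $\ell\le r\le\frac14$. This property does not depend on $y$. If
the pair is not good, then $\NN(x_i),\NN(x_j)\ge c\ell^d$ by \eqref{control}. Since
$(\Psi*\rho)1_{\NN\ge c\ell^d}\le C\ell^{-d}\NN$, such pairs contribute at most $\oo\,\cS$.

For a good pair, freeze $z_0$, $\xi$ and the other particles. As a function of $y$, $H$ is
even, and $\Delta_yH\le1$ because $\Delta(g*\Phi_\eta)\le L^{-d}$. The function $U=X_i-X_j$ is odd,
because $F$ is symmetric. Moreover
\[
2\nabla_yU=(Z_i-Z_j)U+\sqrt\vep\,\big((\chi*\partial_\xi U)(x_i)-(\chi*\partial_\xi U)(x_j)\big),
\]
and the last term is bounded by $C\sqrt\vep\,\ell^{-d/2}\|VU\|$. Hence
$|\nabla_yU|^2\le C(|\mathbf ZX_i|^2+|\mathbf ZX_j|^2)$. By Lemma \ref{odd}, the good pairs contribute at
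most
\[
C\ell\sum_i\ee\Big[\big(|\mathbf ZX_i|^2+|X_i|^2\big)\,
\vep\sum_{j:\,(i,j)\text{ good}}(|x_{ij}|+\ell)^{1-d}\Big].
\]
If the inner sum is not empty, then $\rho(B(x_i,r))\le Cr^d$ for $\ell\le r\le\frac14$. So $\vep$ times
this sum is bounded by $C$. Altogether,
\begin{equation}\label{I}
\mathrm I\ge\sum_i\ee|X_i|^2-C\ell\,\cS .
\end{equation}

\smallskip
\emph{Step 2: the short range term.} Let $i\ne j$ and $b=\vep u(x_{ij})$. Two integrations by
parts give
\begin{multline*}
\ee[b\,A_iF\,A_jF]=\ee\Big[-\vep X_i\cdot\nabla^2u(x_{ij})X_j
+b\big(|Z_jX_i|^2+\vep X_i\cdot K(x_{ij})X_j\big)\\
+\sum_{p,q}Z_{jq}X_{ip}\big(X_{ip}\,\partial_{jq}b+X_{jq}\,\partial_{ip}b\big)\Big].
\end{multline*}
Sum over $i\ne j$. Since $\hat u\ge0$ and $\vep|u|\le C\tau$, the left-hand side adds up to at least
$-C\tau\sum_i\ee(A_iF)^2$. By \eqref{Newton},
\[
|u||K|+|\nabla u|^2\le C(|y|+\eta)^{2-2d}(1+|y|)^{-d-1}.
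\]
A dyadic decomposition, with \eqref{H2} at distances below $\frac14$ and \eqref{control},
\eqref{H1} above, then gives
\[
\vep^2\sum_{i\ne j}\ee\big[(|u||K|+|\nabla u|^2)(x_{ij})\,|X_i|^2\big]\le C\tau\,\cS .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{II}
\mathrm{II}\ge-C\tau\,\cS_0-C\sqrt\tau\,\cS .
\end{equation}

\smallskip
\emph{Step 3: the transverse term.} We have
$\partial_qY_{pq}(x_i)=Z_{iq}\big(Y_{pq}(x_i)\big)-(\chi*VX_{iq})_{pq}(x_i)$. By \eqref{comm},
$\sum_{p,q}Z_{iq}X_{ip}\,Y_{pq}(x_i)=\sqrt\vep\,|Y(x_i)|^2$. An integration by parts therefore gives
\[
\tfrac12\mathrm{III}=\ee\int|Y|^2d\rho+\mathcal R_1+\mathcal R_2,
\]
where
\[
\mathcal R_1=\sqrt\vep\sum_{i,p,q}\ee\big[X_{ip}(\chi*VX_{iq})_{pq}(x_i)\big],\qquad
\mathcal R_2=\sqrt\vep\sum_{i,p,q}\ee\big[E_{iq}X_{ip}Y_{pq}(x_i)\big].
\]
Clearly $|\mathcal R_1|\le C\sqrt\vep\,\ell^{-d/2}\cS\le\oo\,\cS$. For the other two terms we use
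\[
|Y(y)|^2+|\nabla Y(y)|^2\le C\ell^{-C}\int(1+|y-z|)^{-3d}|VF(z)|^2dz .
\]
Cut $\TT$ into cubes $Q$ of side $\asymp1$ and diameter at most $1$, with centres $z_Q$. Then
\begin{align*}
\sqrt\vep\sum_{x_i\in Q}|E_i||X_i||Y(x_i)|
&\le D(Q)^{1/2}\Big(\sum_{x_i\in Q}|X_i|^2\Big)^{1/2}\sup_Q|Y|\\
&\le C\NN(z_Q)\Big(\sum_{x_i\in Q}|X_i|^2+\sup_Q|Y|^2\Big).
\end{align*}
So $|\mathcal R_2|\le\oo\,\cS$ by \eqref{H1}. Writing $\rho-1=(\rho-\rho_\sigma)+\dv\se$ and using
\eqref{control}, we also get
\begin{equation}\label{Y}
\ee\Big|\int|Y|^2d\rho-\|Y\|^2\Big|\le C\ell^{-C}\,\ee\int(\sigma+\NN)|VF|^2dz\le\oo\,\cS .
\end{equation}
Finally $|k|^2+2\hat\chi(k)^2\ge1$ for all $k$. Hence
\begin{equation}\label{III}
\ee\|\nabla VF\|^2+\mathrm{III}\ge\ee\|VF\|^2-\oo\,\cS .
\end{equation}

\smallskip
\emph{Step 4: the diagonal second derivatives.} By \eqref{comm},
\[
\sum_{i\ge1}\ee(A_iF)^2=\DD'-\ee\int|Y|^2d\rho+\mathcal R_1-\sum_i\ee[X_i\cdot(Z_iE_i)X_i].
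\]
Since $\tau\le1$, we have $\log(1/\eta)\le C\Lambda$. By \eqref{ZE}, \eqref{Newton} and \eqref{control},
\[
|Z_iE_i|\le C+C\ell^{-d}\NN(x_i)+C\sum_r\nu_i(r),
\]
where the sum runs over at most $C\Lambda$ dyadic values $r\in[\eta,\frac14]$. With \eqref{H1},
\eqref{H2} and \eqref{Y}, this gives $\cS\le C\Lambda\cS_0+\oo\,\Lambda\cS$. As $\oo\,\Lambda\le C\ell\Lambda$ is
small, $\cS\le C\Lambda\cS_0$.

Inserting \eqref{I}, \eqref{II} and \eqref{III} into \eqref{G2}, we arrive at
\[
\ee(AF)^2\ge(1-C\tau)\cS_0-C\ell\,\cS\ge(1-C\ell\Lambda)\,\cS_0 .
\]
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{(1) The lower bound.} Proposition \ref{Bochner} and Lemma \ref{reduction} give
$\lambda_1^{\rm sym}(\mu)\ge1-C\tau^{c_*}\Lambda$. In the original units this is \eqref{PI}.

\smallskip
\textbf{(2) The upper bound.} Let $k_0=(2\pi/L,0,\dots,0)$ and $F=\sum_je^{ik_0\cdot x_j}$. The
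spectral theorem and the usual $\Gamma_2$ formula give
\[
\lambda_1^{\rm sym}(\mu)\le\frac{\ee|\LL F|^2}{\ee|\nabla F|^2}
=|k_0|^2+\frac\vep N\sum_{i,j}\ee\,v(x_{ij}),\qquad
v(y)=(1-\cos k_0\cdot y)\,\partial_1^2(g*\Phi_\eta)(y).
\]
With $b(k)=\hat\Phi_\eta(k)P_{11}(k)$, the symbol of $v$ is
$\hat v(k)=\frac12\big(b(k+k_0)+b(k-k_0)\big)-b(k)$. So $\hat v(0)\le1$, and for $k\ne0$
\[
|\hat v(k)|\le C|k_0|^2|k|^{-2}(1+\eta|k|)^{-d-1}.
\]
This is trivial for $|k|\le2|k_0|$, and follows from Taylor's formula otherwise. By part (1),
$\ee|\sum_je^{ik\cdot x_j}|^2\le2N|k|^2$ for $k\ne0$. Therefore
\[
\frac\vep N\sum_{i,j}\ee\,v(x_{ij})
=\frac\vep{NL^d}\sum_k\hat v(k)\,\ee\Big|\sum_je^{ik\cdot x_j}\Big|^2
\le1+C|k_0|^2\vep\eta^{-d}.
\]
As $\vep\eta^{-d}=a^{-d}$ and $\beta|k_0|^2=4\pi^2N^{-2/d}$, this proves \eqref{twosided}.

\smallskip
\textbf{(3) The second order estimate.} If $F=F(x)$, then
$AF=-\LL F-\sqrt\vep\sum_i(\chi*\xi)(x_i)\cdot X_i$. Integrate over $\xi$ and use \eqref{control} and
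\eqref{H1}:
\[
\ee(AF)^2\le\ee(\LL F)^2+\sum_i\ee[\Psi*\rho(x_i)|X_i|^2]
\le\ee(\LL F)^2+\EE(F)+\oo\,\cS .
\]
By part (1), $\EE(F)\le2\,\ee(\LL F)^2$. The second assertion of Proposition \ref{Bochner} then
gives $\ee\|\nabla^2F\|_{\rm HS}^2\le\cS\le C\Lambda\,\ee(\LL F)^2$. This inequality is invariant under
our change of units, so it is \eqref{CZ}.
\end{proof}

\section{Exponential convergence of the kinetic dynamics}

We use the hypocoercivity theorem of Dolbeault, Mouhot and Schmeiser \cite{DMS}; see
\cite{GS} for questions of domains. Let $\mathsf S$ be a symmetric and $\mathsf T$ an
antisymmetric operator on a Hilbert space, let $\Pi$ be the orthogonal projection on
$\ker\mathsf S$, and put $\mathsf B=(1+(\mathsf T\Pi)^*\mathsf T\Pi)^{-1}(\mathsf T\Pi)^*$. Assume
that $\Pi\mathsf T\Pi=0$ and that, for positive constants $\lambda_m,\lambda_M,C_M$,
\begin{gather*}
-\langle\mathsf Sf,f\rangle\ge\lambda_m\|(1-\Pi)f\|^2,\qquad
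\|\mathsf T\Pi f\|^2\ge\lambda_M\|\Pi f\|^2,\\
\|\mathsf B\mathsf T(1-\Pi)f\|+\|\mathsf B\mathsf Sf\|\le C_M\|(1-\Pi)f\| .
\end{gather*}
Then $\|e^{t(\mathsf S+\mathsf T)}\|^2\le Ke^{-\nu t}$, with $K,\nu>0$ depending only on
$\lambda_m,\lambda_M,C_M$.

\begin{proof}[Proof of Theorem \ref{thm2}]
We return to the original units and work in the space of symmetric functions of mean
zero in $L^2(\pi^{(N)})$, with norm $\|\cdot\|$. Take
\[
\mathsf S=\gamma(\Delta_v-v\cdot\nabla_v),\qquad
\mathsf T=v\cdot\nabla_x-\beta\sum_{i\ne j}\nabla W(x_{ij})\cdot\nabla_{v_i}.
\]
Then $\Pi$ is the average over the velocities, $\Pi\mathsf T\Pi=0$ and $\lambda_m=\gamma$. The
function $\Pi f$ is symmetric in the positions, so \eqref{PI} gives $\lambda_M=\beta/2$. We have
$(\mathsf T\Pi)^*\mathsf T\Pi=-\LL^{(N)}\Pi$, $\mathsf B\mathsf S=-\gamma\mathsf B$ and
$\|\mathsf Bf\|\le\frac12\|(1-\Pi)f\|$.

Finally, put $w=(1-\LL^{(N)})^{-1}\Pi f$, which is symmetric. Up to a sign, the adjoint of
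$\mathsf B\mathsf T(1-\Pi)$ maps $f$ to $(1-\Pi)\mathsf T^2w=(v\otimes v-I):\nabla^2w$. By
\eqref{CZ}, the squared norm of this function is
\[
2\int\|\nabla^2w\|_{\rm HS}^2\,d\mu^{(N)}\le2C_*\log(1/\beta)\,\|\LL^{(N)}w\|^2
\le2C_*\log(1/\beta)\,\|f\|^2 .
\]
So $C_M$ does not depend on $N$ either, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at
any temperature. \emph{Ann. Probab.} 49 (2021).

\bibitem{BBD} R. Bauerschmidt, T. Bodineau and B. Dagallier. A criterion on the free
energy for log-Sobolev inequalities in mean-field particle systems. arXiv:2503.24372.

\bibitem{BM} S. Becker and A. Menegaki. Spectral gaps for mean-field Coulomb gases.
arXiv:2608.21215.

\bibitem{BCF} F. Bolley, D. Chafa\"i and J. Fontbona. Dynamics of a planar Coulomb gas.
\emph{Ann. Appl. Probab.} 28 (2018).

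\bibitem{BL} J. Boursier and T. Lebl\'e. Existence of a fluid phase for the
two-dimensional one-component plasma. arXiv:2611.17174.

\bibitem{BF} D. Brydges and P. Federbush. Debye screening. \emph{Comm. Math. Phys.} 73
(1980).

\bibitem{Cha} D. Chafa\"i. An optimal Poincar\'e inequality for the complex Ginibre
log-gas. arXiv:2608.19358.

\bibitem{Che} P. R. Chernoff. Essential self-adjointness of powers of generators of
hyperbolic equations. \emph{J. Funct. Anal.} 12 (1973).

\bibitem{DGPS} M. G. Delgadino, R. S. Gvalani, G. A. Pavliotis and S. A. Smith. Phase
transitions, logarithmic Sobolev inequalities, and uniform-in-time propagation of chaos
for weakly interacting diffusions. \emph{Comm. Math. Phys.} 401 (2023).

\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser. Hypocoercivity for linear
kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{GS} M. Grothaus and P. Stilgenbauer. Hypocoercivity for Kolmogorov backward
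evolution equations and applications. \emph{J. Funct. Anal.} 267 (2014).

\bibitem{GLNW} A. Guillin, W. Liu, B. Nectoux and L. Wu. From one particle to $N$
particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases
on the torus. arXiv:2610.35350.

\bibitem{GLWZ} A. Guillin, W. Liu, L. Wu and C. Zhang. Uniform Poincar\'e and logarithmic
Sobolev inequalities for mean field particle systems. \emph{Ann. Appl. Probab.} 32
(2022). arXiv:1909.07051.

\bibitem{Imb} J. Z. Imbrie. Debye screening for jellium and other Coulomb systems.
\emph{Comm. Math. Phys.} 87 (1983).

\bibitem{Led} M. Ledoux. Logarithmic Sobolev inequalities for unbounded spin systems
revisited. \emph{S\'eminaire de Probabilit\'es XXXV}, Lecture Notes in Math. 1755 (2001).

\bibitem{LY} E. H. Lieb and J. Yngvason. Ground state energy of the low density Bose
gas. \emph{Phys. Rev. Lett.} 80 (1998).

\bibitem{LPS} D. Lundholm, F. Portmann and J. P. Solovej. Lieb--Thirring bounds for
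interacting Bose gases. \emph{Comm. Math. Phys.} 335 (2015).

\bibitem{Mag} A. C. Maggs. Dynamics of a local algorithm for simulating Coulomb
interactions. \emph{J. Chem. Phys.} 117 (2002).

\bibitem{MR} A. C. Maggs and V. Rossetto. Local simulation algorithms for Coulomb
interactions. \emph{Phys. Rev. Lett.} 88 (2002).

\bibitem{Mon} P. Monmarch\'e. Equivalence between $N$-particle log-Sobolev inequalities
and non-linear {\L}ojasiewicz inequalities for a class of mean field systems.
arXiv:2609.06574.

\bibitem{Ros} M. Rosenzweig. Uniform logarithmic Sobolev inequalities for the 2D Coulomb
gas at the diffusive temperature scale. arXiv:2608.24863.

\bibitem{Suz} K. Suzuki. Spectral gap for unlabelled Ginibre interacting Brownian
motion. arXiv:2608.17437.

\bibitem{Wang} S. Wang. Uniform log-Sobolev inequalities for mean field particles with
flat-convex energy. arXiv:2408.03283.

\end{thebibliography}

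\end{document}
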